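\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{len}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{kprop}{Key Proposition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\title{Degree growth and generation in $\SL_2(\Z/p\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G40, 05C25, 20D60, 14C17}
\keywords{Cayley graphs, diameter, polynomial method, zero estimates}

\begin{document}
\begin{abstract}
We prove that, for every prime $p$, every connected Cayley graph of $\SL_2(\Z/p\Z)$ has diameter $O((\log p)^{2.14})$. For a Chevalley group of any fixed type we obtain $O((\log p)^{3.16})$, with an exponent that does not depend on the rank. Both bounds come from a growth estimate in which the size of a set is measured by the least degree of a hypersurface containing it.
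\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Given a finite group $G$ and a generating set $A$, write $\Gamma(G,A)$ for the Cayley graph. Its diameter is the least $m$ such that the words of length at most $m$ in $A\cup A^{-1}$ exhaust $G$.

\begin{conj}[Babai, \cite{BS}]
There is an absolute constant $c$ such that $\diam(\Gamma(G,A))\ll(\log|G|)^c$ whenever $G$ is simple and non-abelian.
\end{conj}

Helfgott \cite{He} proved a bound of this form for $\SL_2(\Z/p\Z)$, by showing that $|A\cdot A\cdot A|\gg|A|^{1+\epsilon}$ unless $A$ is very large. Kowalski \cite{Ko} made $c$ explicit. The smallest published value of which we are aware is
\[c=\log_{3/2}8=5.128\ldots,\]
due to Rudnev and Shkredov \cite{RS}. For groups of Lie type of rank $r$, Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS} obtained an exponent $c(r)$; see \cite{BDH} for explicit values. The dependence on $r$ is inherited from $\epsilon$, which must depend on $r$ \cite{PS}.

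In bounded rank one expects $c=1$. This is known when $p$ avoids a sparse, unspecified set of primes, by work of Breuillard and Gamburd \cite{BrG} for $\SL_2$ and of Becker and Breuillard \cite{BB} in general. Our concern is with bounds valid for every prime.

\subsection{Results}
\begin{main}
For every prime $p$ and every generating set $A$ of $\SL_2(\Z/p\Z)$,
\[\diam(\Gamma(\SL_2(\Z/p\Z),A))\ll(\log p)^{c},\qquad c=\tfrac13+\tfrac23\log_{3/2}3=2.1396\ldots.\]
The implied constant is absolute.
\end{main}

From now on, $G$ is a simply connected Chevalley group with irreducible root system, such as $\SL_{r+1}$ or $\mathrm{Sp}_{2r}$. Our method removes the rank from the exponent.

\begin{thm}\label{thm:rank}
For every prime $p$ and every generating set $A$ of $G(\F_p)$,
\[\diam(\Gamma(G(\F_p),A))\ll_G(\log p)^{c'},\qquad c'=\log_{5/3}5=3.1506\ldots.\]
\end{thm}

Fix a realization of $G$ over $\Z$ as a group of matrices of determinant $1$ (the usual one for $\SL_2$). For a finite set $A\subset G(\overline{\F}_p)$, let $\omega(A)$ be the least degree of a polynomial in the matrix entries that vanishes on $A$ but not on all of $G$. Both theorems rest on the growth of $\omega$.

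\begin{kprop}
Let $p$ be sufficiently large and let $A\subset G(\overline{\F}_p)$ be finite and non-empty.
\begin{enumerate}
\item[(a)] If $G=\SL_2$, then $\omega(A\cdot A\cdot A)\gg\min(\omega(A)^{3/2},p^\delta)$.
\item[(b)] For any $G$, we have $\omega(A\cdot A\cdot A\cdot A\cdot A)\gg\min(\omega(A)^{5/3},p^\delta)$.
\end{enumerate}
Here $\delta>0$ and the implied constants depend only on $G$.
\end{kprop}

Part (a) alone gives the exponent $\log_{3/2}3=2.709\ldots$ for $\SL_2$. The further saving in the main theorem comes from a lift to characteristic $0$, which controls words of length up to about $(\log p)^{1/3}$.

\subsection{Techniques}
We use no sum-product estimate and no pivot argument; the earlier growth theorems enter only in the last $O(1)$ steps. Here is the proof of (a) in outline. Let $a=\omega(A)$ and $e=\omega(A\cdot A\cdot A)$. For each $g\in A$, the products $xgy$ with $x,y\in A$ lie on a surface of degree $e$. An interpolation determinant transfers this information to a \emph{generic} $g$, at a price: we get a relation of degree $O(e)$ in $xgy$ and $O(e/a)$ in $x$ (\S\ref{sec:det}). A relation at a generic $g$ can be differentiated with respect to $g$, and we deduce that the product of its two degrees is $\gg a^2$ (\S\ref{sec:gen}). Thus $e^2\gg a^3$.

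This plan was suggested by Lewko's polynomial proof \cite{Le} of the Szemer\'edi--Trotter theorem in positive characteristic (see also \cite{MX}), although no incidence theorem is used. The invariant $\omega$ and the determinants are familiar from transcendence theory \cite{Wa} and from \cite{BP}. Our zero estimate borrows the chains of ideals of \cite{MW,Ph}, differentiation in a parameter as in \cite{EKL}, and Nesterenko's use of a polynomial of least degree to bound multiplicities \cite{Ne}. The lift in \S\ref{sec:small} follows \cite{Br,BrG}; we add a reduction to two parameters, which yields the exponent $1/3$.

\subsection{Work to do}
We do not reach the expected bound $O(\log p)$. The argument would give $(\log p)^{1+o(1)}$ if one could prove the key proposition for $m$-fold products with an exponent $m^{1-o(1)}$. Nor does Theorem \ref{thm:rank} settle Babai's conjecture in unbounded rank, since its implied constant depends on $G$.

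\section{Background and preliminaries}
\subsection{General notation}
Let $K=\overline{\F}_p$ and $n=\dim G$. All constants may depend on $G$. We assume throughout that $p$ exceeds such a constant; the theorems are trivial otherwise. We write $A_m$ for the set of products of at most $m$ elements of $A\cup A^{-1}$, and $A^s$, $G^s$ for Cartesian powers. The exponent $s$ is always bounded.

Let $R_d\subset K[G]$ be the space of functions given by polynomials of degree at most $d$ in the entries, with $R_d=0$ for $d<0$. It is invariant under left and right translation. Put $R_d(G^s)=R_d^{\otimes s}$. By generic freeness, the function $r(d)=\dim R_d$ is the same for all large $p$. It agrees with a polynomial of degree $n$ for large $d$. Hence, for $d,e\ge0$,
\begin{equation}\label{eq:hilb}
r(d)^s\asymp(d+1)^{sn},\qquad r(d)^s-r(d-e)^s\ll e(d+1)^{sn-1}.
\end{equation}

\subsection{Interpolation}
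\begin{lem}\label{lem:hyp}
If an ideal $I\subset K[G^s]$ contains a non-zero $F\in R_e(G^s)$, then the image of $R_d(G^s)$ in $K[G^s]/I$ has dimension $\ll e(d+1)^{sn-1}$.
\end{lem}
\begin{proof}
The kernel contains $F\cdot R_{d-e}(G^s)$. Apply (\ref{eq:hilb}).
\end{proof}

For an integer $a\ge1$, call a finite set $L\subset G^s(K)$ \emph{$a$-independent} if every function $L\to K$ is the restriction of an element of $R_a(G^s)$. Subsets and Cartesian powers of $a$-independent sets are $a$-independent. If $\omega(A)=a$, then $R_{a-1}$ injects into the space of functions on $A$. Therefore
\begin{equation}\label{eq:basis}
\text{$A$ has an $a$-independent subset $B$ with $|B|=r(a-1)\gg a^n$.}
\end{equation}

\begin{lem}\label{lem:mult}
Let $B$ be as in \textup{(\ref{eq:basis})}. If a non-zero $F\in R_e(G^s)$ vanishes to order at least $\mu\geq 1$ at every point of $B^s$, then $e\gg\mu a$.
\end{lem}
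\begin{proof}
For $b\in B^s$, let $\mathfrak m_b$ be its maximal ideal, and choose $\phi_b\in R_a(G^s)$ equal to $1$ at $b$ and to $0$ on the rest of $B^s$. Using the subspaces $\phi_b^\mu R_{\mu-1}(G^s)$, we see that $R_{2\mu a}(G^s)$ maps onto $\bigoplus_bK[G^s]/\mathfrak m_b^\mu$. This space has dimension $\gg(\mu a)^{sn}$, as $G$ is smooth. By Lemma \ref{lem:hyp}, $(\mu a)^{sn}\ll e(\mu a)^{sn-1}$.
\end{proof}

\subsection{Degrees}
We use the following standard facts, with the degree of a reducible variety taken to be the sum of the degrees of its components (\cite{Fu,Hei}). B\'ezout's inequality $\deg(X\cap Y)\le\deg X\deg Y$ holds. Linear projections do not increase degrees. The common zeros in $Y$ of polynomials of degree at most $d$ form a variety of degree at most $d^{\dim Y}\deg Y$. A variety of degree $d$ is the zero set of polynomials of degree at most $d$.

Let $W$ be an integral variety of dimension $w$, and $U\ne0$ a finite-dimensional space of rational functions on it. On a normal projective model of $W$ on which $U$ defines a morphism, the divisor
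\[[U]=-\min_{f\in U\setminus\{0\}}\operatorname{div}(f)\]
is base-point-free. Intersection numbers of such divisors are non-negative and independent of the model. If $UU'$ denotes the span of products, then $[UU']=[U]+[U']$. Write $X\preceq Y$ if $Y-X$ is linearly equivalent to an effective divisor. For example, $[U]\preceq[U']$ if $fU\subset U'$ for some rational function $f\ne0$. If $X\preceq Y$, then replacing $X$ by $Y$ cannot decrease an intersection number whose other factors are base-point-free.

Now let $k$ be an extension of $K$, and let $U\subset k[G^s]$ be a finite-dimensional subspace that contains $1$ and generates $k[G^s]$. For an integral subvariety $W\subset G^s$ over $k$, the number $\deg_UW=[U|_W]^w$ is its degree in the projective embedding given by $U$. We write $\deg W$ when $U=R_1(G^s)$. Up to a bounded factor, this is the degree of $W$ in the space of $s$-tuples of matrices.

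\begin{lem}\label{lem:bez}
Let $k$ and $U$ be as above.
\begin{enumerate}
\item[(a)] If $I\ne0$ is an ideal generated by elements of $U$, then
\[\sum_W\len(\mathcal O_W/I\mathcal O_W)\deg_UW\ll\deg_UG^s.\]
Here $W$ runs over the components over $k$ of the zero set of $I$, and $\mathcal O_W$ is the local ring of $G^s$ along $W$.
\item[(b)] For any integral $W\subset G^s$, the restriction of $U$ to the set $W(k)$ has dimension $\ll\deg_UW$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) It suffices to treat each codimension $j$ separately. Intersect the projective closure of $G^s$ successively with $j$ general linear combinations $Q_1,\dots,Q_j$ of the generators. Between steps, discard the components on which all generators vanish. The result is an effective cycle of degree at most $\deg_UG^s$. If $W$ is a component of codimension $j$, then no discarded variety contains it. Since $\mathcal O_W$ is regular, the coefficient of $W$ in our cycle is $\len(\mathcal O_W/(Q_1,\dots,Q_j))\ge\len(\mathcal O_W/I\mathcal O_W)$.

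(b) Over $\overline k$, an irreducible variety of degree $d$ and dimension $w$ spans a projective space of dimension less than $d+w$. Sum over the geometric components of $W$.
\end{proof}

\subsection{Escaping from hypersurfaces}
The following is a form of the escape lemma of \cite{EMO}.
\begin{lem}\label{lem:esc}
If $A$ generates $G(\F_p)$ and $p$ is large in terms of $d$, then $\omega(A_{r(d)})>d$.
\end{lem}
\begin{proof}
The spaces $E_j=\{f\in R_d:f|_{A_j}=0\}$ decrease, so $E_j=E_{j+1}$ for some $j\le r(d)$. Then $E_j$ is invariant under translation by $A\cup A^{-1}$, and so every $f\in E_j$ vanishes on $G(\F_p)$. A product of boundedly many root subgroups gives a dominant map $\mathbb A^m\to G$ of bounded degree over $\F_p$. The pull-back of $f$ has degree less than $p$ and vanishes on $\F_p^m$. Hence $f=0$.
\end{proof}

\section{Generic products}\label{sec:gen}
In this section and the next, \emph{either $s=2$ and $G=\SL_2$, or $s=3$ and $G$ is arbitrary}. Put $\sigma=sn=\dim G^s$.

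\subsection{Polynomials with two degrees}
For $x\in G^s$ and $\gamma\in G^{s-1}$, define
\[z_\gamma(x)=x_1\gamma_1x_2\cdots\gamma_{s-1}x_s,\qquad x'=(x_1,\dots,x_{s-1}).\]
Let $k$ be the function field $K(G^{s-1})$, and let $g\in G^{s-1}(k)$ be the generic point. Define $V(D,J)\subset k[G^s]$ to be the $k$-span of the functions
\[f(z_g(x))\,\phi(x'),\qquad f\in R_D,\quad\phi\in R_J(G^{s-1}).\]
The map $x\mapsto(z_g(x),x')$ is an automorphism of the variety $G^s$ over $k$. Hence, for $D,J\ge1$,
\begin{equation}\label{eq:vol}
\dim V(D,J)\asymp\deg_{V(D,J)}G^s\asymp\theta^\sigma,\qquad\text{where }\theta=(DJ^{s-1})^{1/s}.
\end{equation}

We need to know what happens when $\gamma$ is perturbed. For $u\in G^{s-1}$ and $\pi_i=x_1\gamma_1\cdots\gamma_{i-1}x_i$, we have
\[z_{u\gamma}(x)=\prod_{i=1}^{s-1}\bigl(1+\pi_i(u_i-1)\pi_i^{-1}\bigr)\cdot z_\gamma(x).\]
The entries of $\pi_i^{\pm1}$ are polynomials of bounded degree in $x'$. Substituting this identity into a polynomial of degree $D$ gives the following.

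\begin{lem}\label{lem:taylor}
There is an integer constant $C_0$ with the following property. For $f\in R_D$, we can write $f(z_{u\gamma}(x))$ as a polynomial in the entries of the $u_i-1$, so that the coefficient of each monomial of degree $j$ is a linear combination of functions $f_1(z_\gamma(x))\phi(x')$ with $f_1\in R_D$ and $\phi\in R_{C_0j}(G^{s-1})$. \qed
\end{lem}

The symbol $\partial$ will denote any right-invariant vector field on $G^{s-1}$, that is, an infinitesimal left translation. It acts as a derivation of $k$, and hence of $k[G^s]=k\otimes K[G^s]$, killing $K[G^s]$. The case $j=1$, $\gamma=g$ of the lemma gives
\begin{equation}\label{eq:der}
\partial V(D,J)\subset V(D,J+C_0).
\end{equation}

\subsection{Subvarieties independent of $g$}
The fibres of $z_g$ have small degree with respect to $V(D,J)$ when $J$ is much smaller than $D$. We show that varieties defined over $K$ do not behave in this way. This is where the simplicity of $G$ is used.

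\begin{lem}\label{lem:etale}
Let $s=3$, and let $g^{(1)},g^{(2)},g^{(3)}\in G^2$ be independent generic points over $K$. Then $\Phi=(z_{g^{(1)}},z_{g^{(2)}},z_{g^{(3)}}):G^3\to G^3$ is \'etale at every $x\in G^3(K)$.
\end{lem}
\begin{proof}
In right-invariant frames, $d\Phi$ is the $3\times3$ block matrix with rows $(1,\Ad\alpha_j,\Ad\beta_j)$, where $\alpha_j=x_1g^{(j)}_1$ and $\beta_j=\alpha_jx_2g^{(j)}_2$. These six elements are independent and generic. So we must show that the determinant is a non-zero function on $G^6$. It is defined over $\Z$ and $p$ is large, so we may check this over $\C$.

Let $\mathsf e,\mathsf h,\mathsf f$ be a principal $\mathfrak{sl}_2$-triple in the Lie algebra $\mathfrak g$. Take $\alpha_1=\beta_1=1$, and let $\alpha_2,\beta_2,\alpha_3,\beta_3$ be the exponentials of $t\mathsf h$, $2t\mathsf f$, $2t\mathsf e$, $-t\mathsf h$. The determinant is then $t^{2n}(\det\Theta+O(t))$, where
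\[\Theta=\begin{pmatrix}\ad\mathsf h&2\ad\mathsf f\\2\ad\mathsf e&-\ad\mathsf h\end{pmatrix}\]
is the action of $\mathsf h\otimes\mathsf h+2\mathsf f\otimes\mathsf e+2\mathsf e\otimes\mathsf f$ on $\mathfrak g\otimes\C^2$. Comparing Casimir operators shows that its eigenvalues on $\operatorname{Sym}^m\C^2\otimes\C^2$ are $m$ and $-m-2$. By \cite{Kos}, $\mathfrak g$ is a sum of modules $\operatorname{Sym}^m\C^2$ with $m\ge2$. Hence $\det\Theta\ne0$.
\end{proof}

\begin{prop}\label{prop:deg}
Let $W\subsetneq G^s$ be an irreducible subvariety of dimension $w$ defined over $K$. Then, for $1\le J\le D$,
\[\deg_{V(D,J)}W\gg\theta^w\deg W.\]
\end{prop}
\begin{proof}
We may assume $w\ge1$. We work over a large algebraically closed extension of $k$. On $W$, let $H=[R_1(G^s)]$, $H'=[R_1(G^{s-1})\circ x']$ and $Z=[R_1\circ z_g]$. Then $Z\preceq H$. Also $H\preceq C(Z+H')$ for a constant $C\geq 1$, since $x_s$ is a polynomial in $z_g(x)$ and $x'$. Hence
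\[2C[V(D,J)]=2C(DZ+JH')\succeq DZ+JH.\]
As $D^iJ^{w-i}\ge\theta^w$ for $i\ge w/s$, it is enough to prove
\begin{equation}\label{eq:mixed}
Z^iH^{w-i}\gg H^w,\qquad i=\lceil w/s\rceil.
\end{equation}

Let $Z_1=Z,Z_2,\dots,Z_s$ be the divisors attached to $s$ independent generic choices of $g$. Every monomial of degree $w$ in the $Z_j$ contains some $Z_j$ at least $i$ times, and so is at most $Z_j^iH^{w-i}$. This number does not depend on $j$, because $W$ is defined over $K$. Thus (\ref{eq:mixed}) follows from
\begin{equation}\label{eq:sum}
H^w\ll(Z_1+\dots+Z_s)^w.
\end{equation}

\emph{Case 1: $s=3$.} Let $\Phi$ be as in Lemma \ref{lem:etale}, and let $Y$ be the closure of $\Phi(W)$. Since $\Phi$ is \'etale at a point of $W$, we have $\dim Y=w$, and $W$ is a component of $\Phi^{-1}(Y)$. Intersecting the graph of $\Phi$ with $G^3\times Y$, we get $\deg W\ll\deg Y$ by B\'ezout's inequality. Since $\deg Y\le(Z_1+Z_2+Z_3)^w$, this proves (\ref{eq:sum}).

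\emph{Case 2: $s=2$, $G=\SL_2$, $w\le4$.} Write $(x,y)$ for a point of $G^2$, so that $H=H_x+H_y$ with the obvious meaning. Put $z=xgy$ and $\tilde z=x\tilde gy$, with $g,\tilde g$ independent and generic. Let $v_1,v_2$ be independent eigenvectors of $g\tilde g^{-1}$, let $u_j=g^{-1}v_j$ for $j=1,2$, and take two further generic vectors $v_3,u_3$. These six vectors define independent generic points of $\mathbb P^1$.

Let $U_j$ be the span of the two coordinates of $xv_j$, and put $\xi_j=[U_j]$. Define $\eta_j$ in the same way from $y^{-1}u_j$. These divisors come from maps to $\mathbb P^1$, so any intersection number containing $\xi_j^2$ or $\eta_j^2$ is zero.

For $j\ne l$, the function $\det(xv_j,xv_l)$ is a non-zero constant, so $1\in U_jU_l$. Thus $U_1U_2U_3$ contains $U_1+U_2$, which is the span $E$ of the entries of $x$. Moreover $[E]=H_x$: as $1=\det x\in EE$, adjoining $1$ to $E$ does not change $[E]$. Arguing likewise for $y$, we obtain
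\begin{equation}\label{eq:xi}
H_x\preceq\xi_1+\xi_2+\xi_3,\qquad H_y\preceq\eta_1+\eta_2+\eta_3.
\end{equation}
Next, $z\tilde z^{-1}=x(g\tilde g^{-1})x^{-1}$. For $j=1,2$ and a suitable eigenvalue $\lambda$ of $g\tilde g^{-1}$, the columns of $z\tilde z^{-1}-\lambda$ therefore span the line through $xv_j$. Also $y^{-1}u_j=z^{-1}xv_j$. Hence
\begin{equation}\label{eq:two}
\xi_1,\xi_2,\eta_1,\eta_2\preceq2(Z_1+Z_2).
\end{equation}

For $j+l=w$, let $M_{j,l}$ be the product of $j$ distinct $\xi$'s and $l$ distinct $\eta$'s. By genericity, it does not matter which ones we take. By (\ref{eq:xi}), $H^w\ll\max M_{j,l}$. If $j,l\le2$, then $M_{j,l}\ll(Z_1+Z_2)^w$ by (\ref{eq:two}). Suppose $j=3$, so that $l\le1$. From $x=zy^{-1}g^{-1}$ we get $\xi_3\preceq H_x\preceq Z+\eta_1+\eta_2+\eta_3$. Thus
\[M_{3,l}\le\xi_1\xi_2Z\eta_1^l+3M_{2,l+1}\ll(Z_1+Z_2)^w.\]
The case $l=3$ is symmetric, and (\ref{eq:sum}) follows.

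\emph{Case 3: $s=2$, $G=\SL_2$, $w=5$.} We prove (\ref{eq:mixed}) directly. The ring $K[G^2]$ is factorial, so the ideal of $W$ has a generator. Represent it by a polynomial $F(x,y)$ of least total degree $d$. Then $\deg W\ll d$. By minimality, the leading form $F_d$ is not in the prime ideal $(\det x,\det y)$. So $F_d$ is non-zero at a generic pair of matrices of rank $1$.

Let $v_1,v_2$ be the columns of $h^{-1}$, where $h\in G$ is generic over $k$, and define $\xi_1,\xi_2$ as before. Consider the map
\[\psi:G^2\to G\times\mathbb P^1\times\mathbb P^1,\qquad(x,y)\mapsto(xgy,xv_1,xv_2).\]
Its generic fibre is the curve
\[t\mapsto(b\tau h,\ g^{-1}h^{-1}\tau^{-1}b'),\qquad\tau=\operatorname{diag}(t,t^{-1}),\]
with $b,b'$ generic. On this curve, $F$ is a Laurent polynomial in $t$. Its coefficients of $t^d$ and $t^{-d}$ are values of $F_d$ at generic pairs of matrices of rank $1$, so they are non-zero. Hence $\psi|_W$ has degree $2d$, and
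\[Z^3H^2\ge Z^3\xi_1\xi_2\ge2d\gg\deg W.\qedhere\]
\end{proof}

\subsection{A zero estimate}
On points defined over $K$, an element of $V(D,J)$ vanishes no more often than a polynomial of degree about $\theta$ would.

\begin{prop}\label{prop:zero}
There is a constant $\delta>0$ with the following property. Let $1\le J\le D\le p^\delta$. If a non-zero $Q\in V(D,J)$ vanishes on an $a$-independent set $L\subset G^s(K)$, then $|L|\ll\theta a^{\sigma-1}$.
\end{prop}
\begin{proof}
Let $T$ be a large integer constant, to be fixed in Step 2. Increasing $D$ and $J$ by bounded factors, we may assume $J\ge C_0\sigma T$. We may also assume $\theta\le a$, since $|L|\ll a^\sigma$. We shall prove the following.

\smallskip
\noindent\emph{Claim. If $D>J$, then a non-zero element of $V(\lfloor D/2\rfloor,J)$ vanishes at all but $O(\theta a^{\sigma-1})$ points of $L$.}
\smallskip

Granting this, apply it repeatedly with $J$ fixed until $D\le J$. The values of $\theta$ decrease geometrically, so $O(\theta a^{\sigma-1})$ points are lost in total. The remaining points are zeros of a non-zero element of $V(J,J)\subset k\otimes R_{2J}(G^s)$. Expanding it in a basis of $k$ over $K$, we find a non-zero element of $R_{2J}(G^s)$ that vanishes on them. By Lemma \ref{lem:hyp}, their number is $\ll Ja^{\sigma-1}\le\theta a^{\sigma-1}$, as required.

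\emph{Step 1: choice of components.} Let $N=\dim V(D,J)$. Vanishing on $L$ is a linear system in $N$ unknowns with coefficients in $R_D(G^{s-1})$. By Cramer's rule, we may assume that the coefficients of $Q$ lie in $R_{DN}(G^{s-1})$. Then $Q$ is a polynomial in $(g,x)$ of degree $D^{O(1)}$.

Let $I_j\subset k[G^s]$ be the ideal generated by all derivatives $\partial_1\cdots\partial_lQ$ with $0\le l\le jT$. Every $I_j$ vanishes on $L$, because the points of $L$ do not depend on $g$. By (\ref{eq:der}), the ideals $I_0\subset\dots\subset I_\sigma$ are generated by elements of $U=V(D,2J)$.

Fix $\ell\in L$. The local dimensions at $\ell$ of the zero sets of $I_0,\dots,I_\sigma$ are non-increasing and lie in $\{0,\dots,\sigma-1\}$. Two consecutive ones must be equal. Hence, for some $j<\sigma$, the zero sets of $I_j$ and $I_{j+1}$ share a component $W$ over $k$ that passes through $\ell$. Choose such a pair $(j,W)$ for every $\ell$. By Lemma \ref{lem:bez}(a) and (\ref{eq:vol}),
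\begin{equation}\label{eq:total}
\sum_{(j,W)}\len(\mathcal O_W/I_j\mathcal O_W)\deg_UW\ll\theta^\sigma,
\end{equation}
where the sum is over the distinct pairs chosen, and the implied constant does not depend on $T$. Call $W$ \emph{stable} if its prime ideal $\mathfrak p$ satisfies $\partial\mathfrak p\subset\mathfrak p$ for all $\partial$.

\emph{Step 2: unstable components.} Suppose $f\in\mathfrak p$ and $\partial f\notin\mathfrak p$. If the length in (\ref{eq:total}) were at most $T$, then $bf^T\in I_j$ for some $b\notin\mathfrak p$. We would then have $\partial^T(bf^T)\in I_{j+1}\subset\mathfrak p$. However, for $p>T$,
\[\partial^T(bf^T)\equiv T!\,b\,(\partial f)^T\not\equiv0\pmod{\mathfrak p}.\]
So the length exceeds $T$, and the unstable components have total degree $\ll\theta^\sigma/T$ with respect to $U$. By Lemma \ref{lem:bez}(b), vanishing at their $k$-points imposes $\ll\theta^\sigma/T$ linear conditions on $U$. The subspace $V(\lfloor D/2\rfloor,J)$ has dimension $\gg\theta^\sigma$. If $T$ is large enough, it therefore contains a non-zero element vanishing at all of these points.

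\emph{Step 3: stable components.} We first show that a stable $W$ is defined over $K$. The prime ideal $\mathfrak P=\mathfrak p\cap K[G^{s-1}\times G^s]$ is preserved by every $\partial$. Its zero set $\mathcal W$ is a component of a variety cut out by polynomials of degree $D^{O(1)}$, namely derivatives of $Q$. So $\mathcal W$ has degree $D^{O(1)}$, and it is the zero set of elements $F\in\mathfrak P$ of degree $D^{O(1)}$.

Take such an $F$, a point $(\gamma,x)\in\mathcal W(K)$, and a root subgroup $u(t)$ of $G^{s-1}$. The polynomial $t\mapsto F(u(t)\gamma,x)$ has degree $D^{O(1)}$, which is less than $p$ if $\delta$ is small. Its derivatives of all orders vanish at $0$, since they are values of elements of $\mathfrak P$. Hence it is zero. The root subgroups generate $G^{s-1}$, so $\mathcal W=G^{s-1}\times W_0$ for an irreducible $W_0$ over $K$. Thus $W$ is the base change of $W_0$.

Let $w=\dim W\le\sigma-1$. The $a$-independence of $L$, Lemma \ref{lem:bez}(b) applied to $R_a(G^s)$, and Proposition \ref{prop:deg} give
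\[|L\cap W|\ll a^w\deg W\ll(a/\theta)^w\deg_UW\le(a/\theta)^{\sigma-1}\deg_UW.\]
By (\ref{eq:total}), the stable components contain $O(\theta a^{\sigma-1})$ points of $L$ in all. Together with Step 2, this proves the claim.
\end{proof}

\section{Determinants and growth}\label{sec:det}
We now produce the polynomial to which Proposition \ref{prop:zero} will be applied.

\begin{prop}\label{prop:extra}
There are integer constants $C_1,C_2\geq 1$ with the following property. Let $A\subset G(K)$ be finite and non-empty, and let $P$ be the product of $2s-1$ copies of $A$. Put
\[a=\omega(A),\qquad e=\omega(P),\qquad D=C_1e,\qquad J=\lceil C_2D/a\rceil.\]
Then some non-zero element of $V(D,J)$ vanishes on $A^s$.
\end{prop}
\begin{proof}
Suppose not, and let $N=\dim V(D,J)$. Take a basis of $V(D,J)$ consisting of functions $f(z_g(x))\phi(x')$. There are $N$ points of $A^s$ at which the values of this basis form an invertible matrix $M(g)$, with one row for each point. The entries lie in $R_D(G^{s-1})$, so
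\[0\ne\det M\in R_{DN}(G^{s-1}).\]

Fix $\gamma\in A^{s-1}$. Let $E\subset K^N$ be spanned by the vectors of values, at our $N$ points, of the functions
\[f(z_\gamma(x))\phi(x'),\qquad f\in R_D,\quad\phi\in R_{(C_0+1)J}(G^{s-1}).\]
At each of these points, $z_\gamma(x)\in P$. By Lemma \ref{lem:hyp}, the restriction of $R_D$ to $P$ has dimension $\ll eD^{n-1}$. Hence
\[\dim E\ll eD^{n-1}J^{\sigma-n}\ll(e/D)N.\]
Choose $C_1$, independently of $J$, so that $\dim E\le N/2$.

Write $g=u\gamma$. The entries of the $u_i-1$ lie in the maximal ideal $\mathfrak m$ of $\gamma$. By Lemma \ref{lem:taylor}, every column of $M$ is congruent modulo $\mathfrak m^J$ to an element of $E\otimes K[G^{s-1}]$. After a change of basis in $K^N$, at least $N/2$ rows of $M$ therefore have all their entries in $\mathfrak m^J$. So $\det M$ vanishes to order at least $JN/2$ at $\gamma$.

This holds for every $\gamma\in A^{s-1}$. Lemma \ref{lem:mult} gives $DN\gg JNa$, which is false if $C_2$ is large enough.
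\end{proof}

\begin{proof}[Proof of the key proposition]
Take $s=2$ for (a) and $s=3$ for (b), and keep the notation of Proposition \ref{prop:extra}. We have $e\ge a\ge1$, since $P$ contains a translate of $A$. We may assume that $a\ge C_2$ and $D\le p^\delta$, as otherwise the conclusion is immediate. Then $J\le D$ and $J\ll e/a$.

Let $B$ be as in (\ref{eq:basis}). Propositions \ref{prop:extra} and \ref{prop:zero}, with $L=B^s$, give $a^\sigma\ll\theta a^{\sigma-1}$. Therefore
\[a^s\ll DJ^{s-1}\ll e^s/a^{s-1},\]
that is, $e\gg a^{2-1/s}$.
\end{proof}

\section{Growth of small sets}\label{sec:small}
In this section $G=\SL_2$. We show that $\omega(A_m)$ grows exponentially for $m$ up to about $(\log p)^{1/3}$.

\subsection{Pairs without short relations}
We quote the strong Tits alternative and a special case of the arithmetic strong Nullstellensatz.

\begin{thm}[Breuillard, \cite{Br}]\label{thm:tits}
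There is an absolute constant $m_0$ with the following property. If a finite set $S\subset\SL_2(\C)$ generates a group that is not virtually solvable, then $S_{m_0}$ contains two elements generating a free group of rank $2$.
\end{thm}

\begin{thm}[D'Andrea, Krick and Sombra, \cite{DKS}]\label{thm:null}
Let $m\geq 1$, and let $f_1,\dots,f_t\in\Z[X,Y]$ have degree at most $m$ and coefficients at most $\exp(m)$ in absolute value. Suppose that $P\in\Z[X,Y]$ vanishes at all their common complex zeros. Then there are positive integers $\nu$ and $j$ such that $\nu P^j$ lies in the ideal $(f_1,\dots,f_t)$ of $\Z[X,Y]$ and $\log\nu\ll_{P,t}m^3$.
\end{thm}

Let $\kappa(x,y)=[[x,y],[x^{-1},y^{-1}]]$. This is a non-trivial word of length at most $16$. It takes the value $1$ whenever $x$ and $y$ lie in a common Borel subgroup.

\begin{prop}\label{prop:girth}
There are absolute constants $C,c_1>0$ with the following property. If $A$ generates $\SL_2(\F_p)$, then $A_C$ contains two elements satisfying no non-trivial relation of length at most $c_1(\log p)^{1/3}$.
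\end{prop}
With an unspecified exponent in place of $1/3$, this is essentially \cite[Cor.\ 1.7]{Br}.
\begin{proof}
A virtually solvable subgroup of $\SL_2(\C)$ either preserves a set of one or two points of $\mathbb P^1$, or is finite of exponent dividing $120$. So the word $\kappa_0(x,y)=\kappa(x^{120},y^{120})$ is identically $1$ on it.

Since $\SL_2(\Z)$ contains a free group of rank $2$, some entry of $\kappa_0(x,yxy^{-1})-1$ is a non-zero function on $G^2$ for large $p$. Its degree is bounded. By Lemma \ref{lem:esc}, there are conjugate elements $\alpha,\beta\in A_{O(1)}$ with $\kappa_0(\alpha,\beta)\ne1$. They have the same eigenvalues and no common eigenvector. In a suitable basis of $K^2$, they are therefore the values of
\[\alpha(X,Y)=\begin{pmatrix}X&1\\0&X^{-1}\end{pmatrix},\qquad\beta(X,Y)=\begin{pmatrix}X&0\\Y&X^{-1}\end{pmatrix}\]
at some point $(\lambda,\mu)\in K^*\times K$. Take an entry of $\kappa_0(\alpha(X,Y),\beta(X,Y))-1$ that is non-zero at $(\lambda,\mu)$. Multiply it by a fixed power of $X$ to get $P\in X\Z[X,Y]$. There are at most four possibilities for $P$.

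Suppose that every pair of words of length at most $m_0$ in $\alpha,\beta$ satisfies a non-trivial relation of length at most $m$. Choose one relation for each pair, write it out in terms of $\alpha(X,Y)$ and $\beta(X,Y)$, and clear denominators. We obtain $O(1)$ polynomials $f_i\in\Z[X,Y]$ that vanish at $(\lambda,\mu)$. They have degree $O(m)$ and coefficients of size $\exp(O(m))$.

At a common complex zero of the $f_i$, either $X=0$, or the two matrices generate a virtually solvable group, by Theorem \ref{thm:tits}. In both cases $P=0$. So Theorem \ref{thm:null} applies. Evaluating at $(\lambda,\mu)$ shows that $p$ divides $\nu$, and thus $\log p\ll m^3$.
\end{proof}

\subsection{From girth to degree}
The next proof combines the zero estimate of \cite{MW} with the use of a solvable law as in \cite{BG}.

\begin{prop}\label{prop:start}
Let $m\ge1$. Suppose that $\alpha,\beta\in\SL_2(K)$ satisfy no non-trivial relation of length at most $32m$, and put $S=\{\alpha,\beta\}$. Then $\omega(S_{3m})^3\gg3^m/m$.
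\end{prop}
\begin{proof}
Let a non-zero $f\in R_d$ vanish on $S_{3m}$. For $0\le j\le3$, set
\[Y_j=\{y\in G:f(by)=0\text{ for all }b\in S_{jm}\}.\]
Then $G\supsetneq Y_0\supset\dots\supset Y_3\ni1$, so $\dim Y_j=\dim Y_{j+1}$ for some $j\leq 2$. Let $W$ be a component of $Y_{j+1}$ of that dimension.

The set $X=\{x\in G:xW\subset Y_j\}$ contains $S_m$. It is the zero set of elements of $R_d$, so it has $O(d^3)$ irreducible components. Every $x\in X$ maps $W$ onto a component of $Y_j$. Hence $X$ is a finite union of left cosets of the stabilizer $H$ of $W$, and its components are cosets of the identity component $H^\circ$. Being connected and proper, $H^\circ$ lies in a Borel subgroup.

Since $|S_m|\ge3^m$, it follows that $\gg3^m/d^3$ reduced words of length at most $2m$ take values in $H^\circ$. Any two of these words commute in the free group. Indeed, two that did not would generate a free group of rank $2$, and substituting them in $\kappa$ would give a non-trivial relation of length at most $32m$. So all of these words lie in one cyclic subgroup, and there are at most $4m+1$ of them. Thus $d^3\gg3^m/m$.
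\end{proof}

\section{The main theorem and further consequences}
It remains to iterate. Let $s$ be as in \S\ref{sec:gen}, and put $\rho=2-1/s$.

\begin{lem}\label{lem:iter}
There is a constant $h_0$ with the following property. If $A\subset G(K)$ is finite, $h_0\le h\le\log p$ and $\log\omega(A_m)\ge h$, then $|A_{m'}|\gg p^\delta$ for some
\[m'\ll m\left(\frac{\log p}{h}\right)^{\log_\rho(2s-1)}.\]
\end{lem}
\begin{proof}
Let $c_0\le1$ be the implied constant in the key proposition. Put $m_j=(2s-1)^jm$ and $h_j=\log\bigl(c_0^{1/(\rho-1)}\omega(A_{m_j})\bigr)$ for $j\ge1$. If $h_0$ is large enough, then $h_1\ge h/2$. The key proposition says that either $h_{j+1}\ge\rho h_j$ or $\omega(A_{m_{j+1}})\ge c_0p^\delta$. Hence $\omega(A_{m_j})\ge c_0p^\delta$ for some $j\le\log_\rho((\log p)/h)+O(1)$. Finally, $|X|\ge\omega(X)$ for every finite set $X$, since $X$ can be covered by $|X|$ hyperplanes.
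\end{proof}

\begin{proof}[Proof of the main theorem]
By Propositions \ref{prop:girth} and \ref{prop:start}, we have $\log\omega(A_m)\gg(\log p)^{1/3}$ for some $m\ll(\log p)^{1/3}$. Lemma \ref{lem:iter} with $s=2$ gives $|A_{m'}|>p^{\delta/2}$ for some
\[m'\ll(\log p)^{\frac13+\frac23\log_{3/2}3}.\]
By the second part of the key proposition of \cite{He}, the Cayley graph of $\SL_2(\F_p)$ with respect to a generating set of more than $p^{\delta/2}$ elements has diameter $O_\delta(1)$. Hence $A_{O(m')}=\SL_2(\F_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
By Lemma \ref{lem:esc}, $\log\omega(A_m)\ge h_0$ for some bounded $m$. Lemma \ref{lem:iter} with $s=3$ gives $|A_{m'}|\gg p^\delta$ for some $m'\ll(\log p)^{\log_{5/3}5}$.

The centre of $G(\F_p)$ has bounded order, and the quotient by it is simple. By \cite{PS,BGT}, a generating set $X$ of this quotient satisfies $|X\cdot X\cdot X|\ge|X|^{1+\epsilon}$ unless $X\cdot X\cdot X$ is the whole quotient, where $\epsilon>0$ depends only on the rank. Applying this $O(1)$ times, we find $m''\ll m'$ with $|A_{m''}|\gg|G(\F_p)|$. Balls of radius $m''$ centred at points spaced $2m''+1$ apart along a geodesic are disjoint. Only $O(1)$ of them fit in the group, so the diameter is $O(m'')$.
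\end{proof}

As in \cite{He}, the diameter bound carries over to random walks.

\begin{cor}
Let $A=A^{-1}$ generate $\SL_2(\Z/p\Z)$. The lazy random walk on its Cayley graph has spectral gap $\gg|A|^{-1}(\log p)^{-4.28}$ and mixing time $O(|A|(\log p)^{5.28})$.
\end{cor}
\begin{proof}
By \cite{DSC}, the gap is at least $1/(2|A|\Delta^2)$, where $\Delta$ is the diameter. A lazy walk has no negative eigenvalues, so its mixing time is $O(\log p)$ times the reciprocal of the gap.
\end{proof}

\end{document}
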